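\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,esint}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\del}{\partial}
\newcommand{\grad}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\oo}{\mathring{\omega}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Self-similar Solutions of 2-D Incompressible Euler Equations\\ with Arbitrary Homogeneous Vorticity}
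\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a self-similar solution of the two-dimensional incompressible Euler equations with initial vorticity $r^{-1/\mu}\oo(\theta)$ for every $\mu>\frac12$ and every finite signed measure $\oo$ on the circle. The only restriction, which is necessary, is that the first Fourier modes of $\oo$ vanish when $\mu=1$. For $\mu\geq1$, the earlier existence theorems require the radial part of the data to dominate \cite{Cho25,SWZ25}. For $\frac12<\mu<1$, large data were treated when $\oo\in L^{2\mu}$ \cite{Cho26a,HQSZ26a}. The main step is an a priori estimate, derived from a Bernoulli function, that depends only on the total variation of $\oo$.
\end{abstract}

\section{Introduction}
This paper concerns the Cauchy problem for an ideal incompressible fluid in the plane,
\begin{equation}\label{eq:euler}
\left\vert\begin{array}{rcl}
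\del_tu+u\cdot\grad u+\grad p&=&0,\\
\dv u&=&0,\\
u(t=0)&=&u_0,
\end{array}\right.
\end{equation}
and the transport equation for its vorticity $\omega=\curl u=\del_1u_2-\del_2u_1$,
\begin{equation}\label{eq:vort}
\left\vert\begin{array}{rcl}
\del_t\omega+\dv(u\omega)&=&0,\\
\omega(t=0)&=&\omega_0.
\end{array}\right.
\end{equation}
By a \emph{weak solution} of \eqref{eq:euler} we mean a divergence-free field $u\in L^2_\loc([0,\infty)\times\R^2)$ with
\[
\int_{\R^2}u_0\cdot\phi(0,\cdot)\,dx+\int_0^\infty\!\!\int_{\R^2}u\cdot\del_t\phi+(u\otimes u):\grad\phi\,dx\,dt=0
\]
whenever $\phi\in C_c^\infty([0,\infty)\times\R^2;\R^2)$ and $\dv\phi=0$. The weak form of \eqref{eq:vort} requires $u\omega$ to be locally integrable. Following DiPerna--Lions \cite{DL89}, we call $\omega$ a \emph{renormalized solution} if, for each bounded continuous $F$, the function $F(\omega)$ is a weak solution of \eqref{eq:vort} with initial value $F(\omega_0)$.

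Global weak solutions exist for $\omega_0\in L^1\cap L^\infty$ by Yudovich \cite{Yud63}, for $\omega_0\in L^1\cap L^p$ by DiPerna--Majda \cite{DM87}, and for measures of one sign in $H^{-1}_\loc$ by Delort \cite{Del91}. A recent preprint of Li \cite{Li26} treats compactly supported signed measures in $H^{-1}$ by convex integration.

We look for \emph{self-similar solutions}
\begin{equation}\label{eq:ss}
u(t,x)=t^{\mu-1}U(t^{-\mu}x),\qquad \omega(t,x)=t^{-1}\Omega(t^{-\mu}x).
\end{equation}
Their initial data are homogeneous. In polar coordinates, with $\theta\in\T=\R/2\pi\mathbb Z$ and $\grad^\perp=(-\del_2,\del_1)$,
\begin{equation}\label{eq:data}
\omega_0=r^{-\frac1\mu}\oo(\theta),\qquad u_0=\grad^\perp\big(r^{2-\frac1\mu}\mathring\psi(\theta)\big),\qquad \Big(2-\frac1\mu\Big)^2\mathring\psi+\mathring\psi''=\oo .
\end{equation}
When $\oo$ is a measure, $\omega_0$ is the measure $r^{1-1/\mu}\,dr\,d\oo(\theta)$ and $\mathring\psi$ is Lipschitz. Such data have infinite total vorticity. Moreover, in the absence of uniqueness, a solution need not inherit the scaling symmetry of its data. The existence of a profile $U$ is therefore a separate problem.

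\subsection{Self-similar solutions and main result}
The first constructions perturb the radial vortex $r^{-1/\mu}$ and produce algebraic spirals. Elling \cite{Ell13,Ell16} treated $\mu>\frac23$ and $N$-fold symmetric data with $N$ large. Shao--Wei--Zhang \cite{SWZ25} reached $\mu>\frac12$ and $N\geq2$, for measures whose nonradial part has total variation at most $\epsilon N^{1/2}|\widehat{\oo}_0|$. Choi removed the symmetry when $\mu>1$.

\begin{theorem}[\cite{Cho25}, Main Theorem]\label{thm:choi}
For each $\mu>1$ there is $\epsilon>0$ with the following property. If $\oo\in L^1(\T)$ and
\begin{equation}\label{eq:small}
\sum_{n\neq0}|n|^{-\frac12}|\widehat{\oo}_n|\leq\epsilon|\widehat{\oo}_0|,
\end{equation}
then \eqref{eq:euler} and \eqref{eq:vort} have a self-similar weak solution with data \eqref{eq:data}. It satisfies $u\in C([0,\infty);L^2_\loc)$ and $\omega\in C([0,\infty);L^1_\loc)$, and $U$ is continuous.
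\end{theorem}

Large data were then treated in the range where the velocity decays at infinity. Choi \cite{Cho26a} did this for $u_0\in C^1(\R^2\setminus\{0\})$, and Hou--Qin--Song--Zhang proved the following.

\begin{theorem}[\cite{HQSZ26a}, Theorem 1.1]\label{thm:hou}
Let $\frac12<\mu<1$ and $\oo\in L^{2\mu}(\T)$. Then \eqref{eq:euler} has a self-similar weak solution $u\in C([0,\infty);L^2_\loc)$ with data \eqref{eq:data}, whose vorticity is transported by a measure-preserving flow.
\end{theorem}

Both proofs use the conservation of $\norm{\omega}_{L^{2\mu,\infty}}$, which is finite exactly when $\oo\in L^{2\mu}$. For $\oo\in L^1\setminus L^{2\mu}$, every set $\{|\omega_0|>c\}$ has infinite area, so the distribution function gives no bound. Our result covers all exponents and all angular measures.

\begin{mainthm}
Let $\mu>\frac12$ and let $\oo$ be a finite signed measure on $\T$. If $\mu=1$, assume that $\widehat{\oo}_{\pm1}=0$. Let $\omega_0,u_0$ be given by \eqref{eq:data}. Then there is a divergence-free $U\in L^2_\loc(\R^2)$, whose vorticity $\Omega$ is a locally finite measure, such that \eqref{eq:ss} defines a weak solution $u\in C([0,\infty);L^2_\loc)$ of \eqref{eq:euler} with $u(0)=u_0$. As $t\to0+$, $\omega(t)\rightharpoonup\omega_0$ as locally finite measures. In addition:
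\begin{enumerate}[label=(\alph*)]
\item Suppose $\oo\in L^p(\T)$ with $1\leq p\leq\infty$. Then $\omega(t)=\omega_0\circ a_t$ for measure-preserving maps $a_t$ of $\R^2$, and $\omega\in C([0,\infty);L^q_\loc)$ for $q\in[1,p]\cap[1,2\mu)$. The vorticity is a renormalized solution of \eqref{eq:vort}. It is also a weak solution if $p\geq\frac43$ and $\mu>\frac23$.
\item Suppose $\mu>1$ and $\oo\in L^2(\T)$. Then $U$ is continuous.
\end{enumerate}
\end{mainthm}

\noindent\textit{Remark 1}. The conditions involving $\mu$ are necessary. For $0<\mu\leq\frac12$, no nonzero field of degree $1-\frac1\mu$ lies in $L^2_\loc$. For $\mu=1$, the initial value of a solution \eqref{eq:ss} is homogeneous of degree $0$. Its stream function is $r\mathring\psi(\theta)$, and $\oo=\mathring\psi+\mathring\psi''$ has no first modes. In this case \eqref{eq:data} determines $u_0$ up to a constant vector, and the theorem holds for every choice. For $\mu\neq1$, $u_0$ is unique.

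\smallskip
\noindent\textit{Remark 2}. For $\mu>1$ and $\oo\in L^2$, every conclusion of Theorem \ref{thm:choi} holds without \eqref{eq:small}. For $\frac12<\mu<1$, the class $L^{2\mu}$ of Theorem \ref{thm:hou} is enlarged to all measures. The endpoint $\mu=1$, which the method of \cite{Cho26a} does not reach, is included.

\smallskip
\noindent\textit{Remark 3}. For their own data, the perturbative constructions give information that we do not recover. They describe the spiral, and Theorem \ref{thm:choi} gives a continuous $U$, with $u\omega$ locally integrable, for every $\oo\in L^1$ that satisfies \eqref{eq:small}. We do not know whether (b) holds for all $\oo\in L^1$. We make no claim of uniqueness.

\subsection{Vortex sheets and non-uniqueness}
If $\oo$ is a finite combination of Dirac masses, then $\omega_0$ is a vortex sheet on finitely many rays. One ray with $\mu=\frac23$ is Kaden's problem \cite{Kad31}, and sheets with two branches were computed by Pullin \cite{Pul89}. Shao--Wei--Zhang \cite{SWZ26} construct rolled-up sheets with many equal branches. The Main Theorem gives a self-similar weak solution for any number of rays, at any angles and with strengths of either sign, subject to the condition at $\mu=1$. We do not prove that its vorticity stays on curves.

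Self-similar flows have also been studied as a route to non-uniqueness, for instance in the simulations of Bressan--Shen \cite{BS21}, whose data are supported in wedges and are far from radial. Profiles with several sinks are constructed in \cite{CC26}. Our argument makes no assumption on the number or position of the sinks. For recent results on non-uniqueness with vorticity in $L^1\cap L^p$, see \cite{Cho26b,Coi26,HQSZ26b}.

\section{Self-similar Equations and Regularized Profiles}\label{sec:2}
We fix $\mu>\frac12$ and set
\[
\alpha=\frac1\mu\in(0,2),\qquad \kappa=2\mu-1=\mu(2-\alpha),\qquad \lambda=\frac{\kappa\mu}2,\qquad \gamma=\min\Big\{\alpha,\frac12\Big\},\qquad \sigma=\frac\gamma3 .
\]
We write $B_R(z)$ for open discs, $B_R=B_R(0)$, and $x^\perp=(-x_2,x_1)$. Integrals over circles are taken with respect to arclength, and $\nn$ is the outer normal. The Biot--Savart kernel is $K(x)=x^\perp/(2\pi|x|^2)$. Until section \ref{sec:5}, the constants in $\lesssim$ depend only on $\mu$.

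The field \eqref{eq:ss} solves the Euler equations for $t>0$ if and only if
\begin{equation}\label{eq:profile}
(\mu-1)U-\mu x\cdot\grad U+\dv(U\otimes U)+\grad P=0,\qquad \dv U=0,
\end{equation}
for some distribution $P$. This system is invariant under the \emph{translations} and \emph{dilations}
\begin{equation}\label{eq:sym}
U\mapsto U(\cdot+z)-\mu z,\qquad U\mapsto R^{-1}U(R\,\cdot).
\end{equation}
For any field $U$ we write
\[
V=U-\mu x,\qquad \Omega=\curl U,\qquad \chi=\dv U,\qquad \nu=|\Omega|+|\chi| .
\]
We will use the identities
\begin{equation}\label{eq:ident}
\dv\Big(U\otimes U-\frac{|U|^2}2I\Big)=\chi U+\Omega U^\perp,\qquad \Omega x^\perp=U+x\cdot\grad U-\grad(x\cdot U).
\end{equation}
The first holds for $U\in H^1_\loc$ and the second for all distributions.

For a smooth solution, the curl of \eqref{eq:profile} reads $\dv(\Omega V)+\kappa\Omega=0$. Since $\dv V=-2\mu$, the vorticity grows exponentially along the trajectories of $V$. Our regularization keeps this equation and relaxes incompressibility on a set of small area, so that the growth stops.

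\subsection{Regularized profiles}
Fix $p_0>\max\{2,2\mu\}$. A continuous field $U$ is \emph{admissible} if
\[
\Omega,\chi\in L^{p_0}\cap L^\infty,\qquad 0\leq\chi\leq1,\qquad |U(x)|\leq C_U(1+|x|)^{1-2/p_0}
\]
for some $C_U$. Such a field is locally log-Lipschitz and lies in $W^{1,q}_\loc$ for all $q<\infty$. Thus $V$ has a unique global flow $X_s$ of homeomorphisms, and Liouville's formula holds:
\begin{equation}\label{eq:liouville}
\int\zeta\,dx=\int(\zeta\circ X_s)J_s\,dx,\qquad J_s=\exp\int_0^s(\chi\circ X_{s'}-2\mu)\,ds'.
\end{equation}
In particular, $e^{-2\mu s}\leq J_s\leq e^{-\kappa s}$ for $s\geq0$.

\begin{lemma}\label{lem:label}
If $U$ is admissible, the limit $a(x)=\lim_{s\to\infty}e^{-\mu s}X_{-s}(x)$ exists locally uniformly, and
\begin{equation}\label{eq:label}
a\circ X_s=e^{-\mu s}a,\qquad |a(x)-x|\leq C(1+|x|)^{1-2/p_0}.
\end{equation}
The constant and the rate of convergence depend on $U$ only through $C_U$. Every level set of $\rho=|a|$ is compact and has measure zero.
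\end{lemma}
\begin{proof}
The curve $y(s)=e^{-\mu s}X_{-s}(x)$ solves $y'=-e^{-\mu s}U(e^{\mu s}y)$. For $s\geq0$ this gives
\[
|y'|\leq C_Ue^{-2\mu s/p_0}(1+|y|)^{1-2/p_0}.
\]
By Gr\"onwall's inequality $1+|y|\leq C(1+|x|)$. The convergence, \eqref{eq:label} and the compactness of the level sets follow. The set $\{\rho=0\}$ is invariant under a flow that strictly contracts area, so it is null. If $\{\rho=c\}$ had positive measure for some $c>0$, so would the uncountably many disjoint sets $\{\rho=e^{-\mu s}c\}$, which is impossible.
\end{proof}

In the original variables, $a(x)$ is the initial position of the particle that is at $x$ at time $1$. We call it the \emph{label} of $x$.

\begin{definition}
Let $h\in C(\T)$ and $\eps>0$. An \emph{$\eps$-profile with data $h$} is an admissible field for which
\begin{equation}\label{eq:reg}
\Omega=\max\{\rho,\eps\}^{-\alpha}h(\arg a),\qquad \chi=\one_{\{\rho<\eps\}}\qquad\text{a.e.}
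\end{equation}
\end{definition}

A translate \eqref{eq:sym} of an $\eps$-profile is an $\eps$-profile with the same data and with label $a(\cdot+z)$. Its dilate by $R$ is an $\eps/R$-profile with data $R^{-\alpha}h$ and label $R^{-1}a(R\,\cdot)$.

\begin{lemma}
Every $\eps$-profile satisfies
\begin{equation}\label{eq:cons}
\dv(\Omega V)+\kappa\Omega=0,\qquad \dv(|\Omega|V)+\kappa|\Omega|=0
\end{equation}
in distributions. For all Borel functions $\zeta\geq0$,
\begin{equation}\label{eq:push}
\int\zeta(a(x))\,dx=\int\zeta(y)\max\{1,\eps/|y|\}^\alpha\,dy.
\end{equation}
In particular,
\begin{equation}\label{eq:mass}
\int_{\{\rho\leq R\}}|\Omega|\,dx=\frac{\norm h_{L^1}R^{2-\alpha}}{2-\alpha},\qquad \int\chi\,dx=\frac{2\pi\eps^2}{2-\alpha}.
\end{equation}
\end{lemma}
\begin{proof}
Let $w=\max\{\rho,\eps\}^{-\alpha}$. Along trajectories in $\{\rho>0\}$, $\arg a$ is constant and $\frac d{ds}\log w=1-\chi$. Hence each $f\in\{w,\Omega,|\Omega|\}$ satisfies $(f\circ X_s)J_s=e^{-\kappa s}f$, and \eqref{eq:liouville} gives
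\[
\int f\zeta\,dx=e^{-\kappa s}\int f\,(\zeta\circ X_s)\,dx .
\]
Differentiating at $s=0$ with $\zeta\in C_c^\infty$ proves \eqref{eq:cons}. Now take $f=w$, and replace $\zeta$ by $\zeta\circ a$ with $\zeta\in C_c(\R^2\setminus\{0\})$. After the substitution $x=e^{\mu s}y$, \eqref{eq:label} gives
\[
\int w\,\zeta(a)\,dx=\int e^sw(e^{\mu s}y)\,\zeta\big(e^{-\mu s}a(e^{\mu s}y)\big)\,dy\longrightarrow\int|y|^{-\alpha}\zeta(y)\,dy\qquad(s\to\infty).
\]
This is \eqref{eq:push}, since $w$ is a function of $a$ and $\{a=0\}$ is null.
\end{proof}

\subsection{The Bernoulli function}
The first equation in \eqref{eq:cons} says that $\kappa V+\Omega V^\perp$ is curl-free. So every $\eps$-profile has a locally Lipschitz function $H$, unique up to a constant, with
\begin{equation}\label{eq:H}
\lambda\grad H=-\kappa V-\Omega V^\perp .
\end{equation}
We set $b=H-|x|^2$, so that
\begin{equation}\label{eq:b}
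\lambda\grad b=-\kappa U-\Omega V^\perp=-\kappa U-\Omega U^\perp+\mu\Omega x^\perp .
\end{equation}
On the open, dense, invariant set $\{\rho>0\}$, $\Omega$ is continuous and $H$ is $C^1$. There
\begin{equation}\label{eq:mono}
V\cdot\grad H=-\frac2\mu|V|^2 .
\end{equation}
By continuity, $H$ is nonincreasing along every trajectory. Backward trajectories in $\{\rho>0\}$ go to infinity, so
\begin{equation}\label{eq:max}
\sup_{B_r}H\leq\max_{\del B_r}H .
\end{equation}

Bernoulli functions are a familiar tool for self-similar flows; see \cite{NRS96} for the Navier--Stokes equations and \cite{CIV26} for the three-dimensional Euler equations. Their use together with well-chosen circles and level sets goes back to work on steady plane flows \cite{GW78,Ami88}. Here we use \eqref{eq:mono} to bound the travel time of a particle from below.

\subsection{Organization of the paper}
The proof rests on two statements about regularized profiles.

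\begin{theorem}\label{thm:exist}
For every $h\in C(\T)$ and $\eps>0$, there is an $\eps$-profile with data $h$.
\end{theorem}

\begin{definition}
A field $U\in L^1_\loc$ is \emph{$\delta$-flat} if $\int_{B_R}|U|=o(R^3)$ as $R\to\infty$, its curl and divergence are measures, and
\[
\Big|\fint_{B_1}U\Big|\leq\delta,\qquad \nu(B_R)\leq\delta R^{2-\gamma}\quad\text{for all }R\geq1 .
\]
\end{definition}

\begin{theorem}\label{thm:apriori}
There are $\delta_0,\eta,C>0$, depending only on $\mu$, such that every $\eps$-profile with $\norm h_{L^1}+\eps^2\leq\eta$ has a $\delta_0$-flat translate. For $R\geq1$, $x\in B_R$ and $s\geq0$, this translate satisfies
\begin{gather}
|X_{-s}(x)|\leq e^{\mu s}(R+CR^{1-\sigma}),\qquad \rho(x)\leq R+CR^{1-\sigma},\qquad |X_s(x)|\leq CR,\label{eq:traj}\\
\nu(B_R)\leq CR^{2-\alpha},\qquad \norm U_{L^2(B_R)}\leq C_R,\label{eq:unif}
\end{gather}
where $C_R$ depends only on $\mu$ and $R$.
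\end{theorem}

The smallness of $\norm h_{L^1}$ is only a choice of the unit of length, since a dilation multiplies $h$ by $R^{-\alpha}$. The remaining sections are arranged as follows.
\begin{itemize}
\item Section \ref{sec:3} proves Theorem \ref{thm:exist} by a fixed point argument.
\item Section \ref{sec:4} proves Theorem \ref{thm:apriori}. Flatness implies $H\approx|x|^2$ on most large circles. By \eqref{eq:mono}, no particle can then arrive from far away, and \eqref{eq:mass} improves the flatness.
\item Section \ref{sec:5} removes the regularization and proves the Main Theorem.
\end{itemize}

\section{Construction of Regularized Profiles}\label{sec:3}
A fixed point formulation in terms of labels was used in \cite{HQSZ26a}, with a mollified velocity. We need the regularization \eqref{eq:reg} because it preserves \eqref{eq:mono} exactly.

We identify $\R^2$ with $\mathbb C$ and write $\bar U=U_1-\mathrm iU_2$, so that $2\bar\del\,\bar U=\chi-\mathrm i\Omega$.

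\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $M=2\pi\eps^2/(2-\alpha)$. For a constant $\Lambda$ chosen below, put
\[
\mathcal S=\Big\{(\Omega,\chi):\ |\Omega|\leq\eps^{-\alpha}\norm h_{L^\infty},\ \ \norm\Omega_{L^{p_0}}\leq\Lambda,\ \ 0\leq\chi\leq1,\ \ \int\chi\leq M\Big\}.
\]
This set is convex, and it is compact and metrizable in the weak topology of $L^{p_0}\times L^{p_0}$. For $(\Omega,\chi)\in\mathcal S$ define
\[
\bar U(x)=\frac1{2\pi}\int\Big(\frac1{x-y}+\frac1y\Big)(\chi-\mathrm i\Omega)(y)\,dy .
\]
The difference of the kernels at $x$ and $x'$ has $L^{p_0'}$ norm $C|x-x'|^{1-2/p_0}$, and the kernel vanishes at $x=0$. So $U$ is admissible, with curl $\Omega$ and divergence $\chi$, and its H\"older seminorm and $C_U$ are bounded on $\mathcal S$. Let $\mathcal T(\Omega,\chi)$ be the pair on the right-hand sides of \eqref{eq:reg}, computed with the label of $U$.

\emph{Invariance.} Let $A(l)=|\{\rho<l\}|$. By \eqref{eq:label}, $A(l)/(\pi l^2)\to1$ as $l\to\infty$. Since $X_s\{\rho<l\}=\{\rho<e^{-\mu s}l\}$, formula \eqref{eq:liouville} gives
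\[
\frac d{ds}A(e^{-\mu s}l)\leq M-2\mu A(e^{-\mu s}l).
\]
Hence $A(l)\leq e^{-2\mu s}A(e^{\mu s}l)+M/(2\mu)$ for $s\geq0$. Letting $s\to\infty$,
\[
A(l)\leq\pi l^2+\frac{\alpha\pi\eps^2}{2-\alpha}\leq\frac{2\pi l^2}{2-\alpha}\qquad\text{for }l\geq\eps .
\]
In particular $A(\eps)\leq M$. Since $\alpha p_0>2$,
\[
\int\max\{\rho,\eps\}^{-\alpha p_0}dx=\alpha p_0\int_\eps^\infty l^{-\alpha p_0-1}A(l)\,dl
\]
is bounded independently of $\Lambda$. Thus $\mathcal T(\mathcal S)\subset\mathcal S$ if $\Lambda$ is large.

\emph{Continuity.} Let $(\Omega_n,\chi_n)\rightharpoonup(\Omega,\chi)$ in $\mathcal S$. Then $U_n\to U$ pointwise, and locally uniformly by the H\"older bound. The trajectories of $V$ are unique, so the flows converge locally uniformly. By Lemma \ref{lem:label}, so do the labels. Therefore $\mathcal T(\Omega_n,\chi_n)\to\mathcal T(\Omega,\chi)$ pointwise outside the null set $\{\rho=0\}\cup\{\rho=\eps\}$, and hence weakly.

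The Schauder--Tychonoff theorem gives a fixed point, and its field $U$ is an $\eps$-profile.
\end{proof}

\section{A Priori Estimates}\label{sec:4}
\subsection{Flat vector fields}
For a compactly supported complex measure $f$, let $\mathcal Cf(x)=\frac1{2\pi}\int\frac{df(y)}{x-y}$. The field associated with $\mathcal C(-\mathrm i\Omega)$ is $K*\Omega$.

\begin{lemma}\label{lem:flat}
(a) Let $U$ be $\delta$-flat and $R\geq1$. Then $\bar U=\mathcal C(\one_{B_{2R}}(\chi-\mathrm i\Omega))+g_R$, where $g_R$ is holomorphic in $B_{2R}$, and
\[
\sup_{B_R}\big(|g_R|+R|g_R'|\big)\lesssim\delta R^{1-\gamma},\qquad \int_{B_R}|U|\lesssim\delta R^{3-\gamma}.
\]
(b) If $U$ is $\delta$-flat, $z\in\R^2$ and $R>0$, then $\int_0^R\norm U_{L^4(\del B_r(z))}\,dr\leq C_{R,z}\,\delta$.

\noindent(c) The set of $\delta$-flat fields is compact in $L^1_\loc$. If $U_n\to U$ in this set, then for all $z$ and $R$,
\[
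\int_0^R\norm{U_n-U}_{L^2(\del B_r(z))}\,dr\to0 .
\]
\end{lemma}
\begin{proof}
(a) Put $f=\chi-\mathrm i\Omega$ and $G(x)=\frac1{2\pi}\int_{|y|\geq2R}(\frac1{x-y}+\frac1y)\,df(y)$. For $L\geq R$,
\[
\int_{B_L}|G|\lesssim L\,\nu(B_{2L})+L^2\int_{2R\leq|y|<2L}\frac{d\nu}{|y|}+L^3\int_{|y|\geq2L}\frac{d\nu}{|y|^2}\lesssim\delta L^{3-\gamma}.
\]
So $\bar U-\mathcal C(\one_{B_{2R}}f)-G$ is an entire function whose mean modulus on $B_L$ is $o(L)$. It is therefore constant, and $|g_R'|=|G'|\lesssim\delta R^{-\gamma}$ on $B_R$. Also $\norm{\mathcal C(\one_{B_{2R}}f)}_{L^1(B_R)}\lesssim\delta R^{3-\gamma}$. Thus the mean oscillation of $U$ on $B_R$ is $\lesssim\delta R^{1-\gamma}$. Summing over dyadic radii gives $|\fint_{B_R}U|\lesssim\delta R^{1-\gamma}$, and the remaining bounds follow.

(b) We have $\norm{|\cdot-y|^{-1}}_{L^4(\del B_r(z))}\lesssim\big||y-z|-r\big|^{-3/4}$. This is integrable over $r\in(0,R)$, uniformly in $y$. Apply (a) on a disc containing $B_R(z)$, and use Minkowski's inequality.

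(c) Precompactness follows from (a), Montel's theorem, and the continuity of translations of $1/x$ in $L^1_\loc$. Limits are $\delta$-flat by (a) and lower semicontinuity. The last claim follows from (b), the inequality $\norm\cdot_{L^2}\leq\norm\cdot_{L^1}^{1/3}\norm\cdot_{L^4}^{2/3}$ on each circle, and H\"older's inequality in $r$.
\end{proof}

\subsection{The Bernoulli function on large circles}
Flatness does not directly control the product $\Omega V^\perp$ in \eqref{eq:b}. The next lemma controls it between two level sets of $H$.

\begin{lemma}\label{lem:flux}
For an $\eps$-profile, suppose that $c<c'$ and $H>c'$ on $\del B_r$. Then
\[
\int_{B_r\cap\{c<H<c'\}}|\Omega||V|\,dx\leq\sqrt{\lambda(c'-c)}\int_{B_r}|\Omega|\,dx .
\]
\end{lemma}
\begin{proof}
The function $\zeta=\one_{B_r}\min\{(c'-H)_+,c'-c\}$ is Lipschitz and compactly supported. By \eqref{eq:cons}, $\int|\Omega|V\cdot\grad\zeta=\kappa\int|\Omega|\zeta$. With \eqref{eq:mono}, this becomes
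\[
\int_{B_r\cap\{c<H<c'\}}|\Omega||V|^2=\lambda\int|\Omega|\zeta\leq\lambda(c'-c)\int_{B_r}|\Omega| .
\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

We measure the deviation of $H$ from $|x|^2$ on a circle by
\[
E(r)=\min\Big\{r^{-2}\max_{\del B_r}|b|,\ \frac14\Big\}.
\]

\begin{prop}\label{prop:circles}
There is $\delta_0>0$, depending only on $\mu$, with the following property. If an $\eps$-profile is $\delta$-flat and $\delta\leq\delta_0$, then the additive constant in $H$ can be chosen so that
\begin{equation}\label{eq:circles}
\int_R^{2R}E(r)\,dr\lesssim\delta R^{1-\gamma}\qquad\text{for all }R\geq1 .
\end{equation}
\end{prop}
\begin{proof}
We claim that there is $C_1=C_1(\mu)$ such that, for each $R=2^k$ with $k\geq0$, some $c_R\in\R$ satisfies
\begin{equation}\label{eq:ind}
\int_{B_R}\Big(|\grad w_R|+\frac{w_R}R\Big)\leq C_1\delta R^{3-\gamma},\qquad w_R=\min\Big\{|b-c_R|,\frac{R^2}4\Big\}.
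\end{equation}
We argue by downward induction on $k$. For all sufficiently large $R$, depending on the profile, we have $|V|\leq2\mu R$ on $B_R$. Then \eqref{eq:b} and Lemma \ref{lem:flat}(a) give $\int_{B_R}|\grad b|\lesssim\delta R^{3-\gamma}$. So \eqref{eq:ind} holds with $c_R=\fint_{B_R}b$, by Poincar\'e's inequality.

Suppose that \eqref{eq:ind} holds for some $R\geq2$, and that $C_1\delta_0\leq\frac1{50}$. For a.e.\ $r$ we have $\max_{\del B_r}w_R\leq\int_{\del B_r}(|\grad w_R|+\frac{w_R}{2\pi r})$. Hence
\begin{equation}\label{eq:wcircle}
\int_{R/2}^R\max_{\del B_r}w_R\,dr\leq C_1\delta R^{3-\gamma}.
\end{equation}
So there is $r\in(\frac9{10}R,R)$ with $|b-c_R|<R^2/4$ on $\del B_r$. On this circle, $H>c_R+R^2/2$. On the other hand,
\[
B_{R/2}\cap\{|b-c_R|<R^2/4\}\subset B_r\cap\{c_R-R^2/4<H<c_R+R^2/2\}.
\]
Let $T$ be $b-c_R$ truncated at the levels $\pm R^2/4$. By \eqref{eq:b} and Lemmas \ref{lem:flat}(a) and \ref{lem:flux},
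\begin{equation}\label{eq:T}
\int_{B_{R/2}}|\grad T|\lesssim\int_{B_R}|U|+R\,\nu(B_R)\lesssim\delta R^{3-\gamma}.
\end{equation}
The constant here does not depend on $C_1$.

Let $\bar T=\fint_{B_{R/2}}T$ and $c_{R/2}=c_R+\bar T$. Since $|T|=w_R$, \eqref{eq:ind} gives $|\bar T|\leq R^2/20$. Where $|b-c_R|\geq R^2/4$, both $|b-c_{R/2}|$ and $|T-\bar T|$ exceed $R^2/16$. Elsewhere they are equal. Therefore
\[
w_{R/2}=\min\{|T-\bar T|,R^2/16\}.
\]
Now \eqref{eq:T} and Poincar\'e's inequality give \eqref{eq:ind} at $R/2$, provided $C_1$ was fixed large enough in terms of $\mu$. This proves the claim.

By \eqref{eq:ind} at $R$ and $R/2$, there is a point of $B_{R/2}$ where $w_R+w_{R/2}\lesssim\delta R^{2-\gamma}$. If $\delta_0$ is small, neither function is truncated there, so $|c_R-c_{R/2}|\lesssim\delta R^{2-\gamma}$. Normalize $H$ by $c_1=0$. Then $|c_R|\lesssim\delta R^{2-\gamma}$. For $r\in(R/2,R)$ we have $E(r)\leq4R^{-2}(\max_{\del B_r}w_R+|c_R|)$, so \eqref{eq:circles} follows from \eqref{eq:wcircle}.
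\end{proof}

From now on $H$ is normalized in this way. We decrease $\delta_0$ finitely many times below. In particular, we may assume that $E<\frac14$ on at least half of each interval $(R,2R)$ with $R\geq1$.

\subsection{Travel times}
\begin{prop}\label{prop:travel}
Every $\delta_0$-flat $\eps$-profile satisfies \eqref{eq:traj}, with $C$ depending only on $\mu$.
\end{prop}
\begin{proof}
Let $l_0=R$ and $l_{j+1}=l_j+l_j^{1-\sigma}$. By \eqref{eq:circles} and $\gamma=3\sigma$, there are radii $r_j\in(l_{2j},l_{2j+1})$ with $E(r_j)\lesssim\delta_0r_j^{-2\sigma}$. For small $\delta_0$ this is less than $\frac14$, so
\[
|H-r_j^2|\lesssim r_j^{2-2\sigma}\qquad\text{on }\del B_{r_j}.
\]
Put $d_j=r_{j+1}/r_j-1$. By construction $r_j^{-\sigma}\leq d_j\lesssim r_j^{-\sigma}$, and therefore
\[
\sum_jd_j^2\lesssim\sum_jr_j^{-1-\sigma}(r_{j+1}-r_j)\lesssim R^{-\sigma}.
\]
Suppose a trajectory in $\{\rho>0\}$ goes from $\del B_{r_{j+1}}$ to $\del B_{r_j}$ in time $\tau$. Along it, $H$ drops by at most $r_j^2(2d_j+Cd_j^2)$. By the Cauchy--Schwarz inequality and \eqref{eq:mono},
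\[
r_j^2d_j^2\leq\tau\int_0^\tau|V|^2\,ds\leq\frac{\mu\tau}2\,r_j^2(2d_j+Cd_j^2).
\]
Hence
\begin{equation}\label{eq:time}
\mu\tau\geq d_j-Cd_j^2\geq\log\frac{r_{j+1}}{r_j}-Cd_j^2 .
\end{equation}

Let $x\in B_R$ with $\rho(x)>0$, and let $s\geq0$. If $|X_{-s}(x)|<r_0$, the first bound in \eqref{eq:traj} is clear. Otherwise $r_k\leq|X_{-s}(x)|<r_{k+1}$ for some $k$, and the backward trajectory has reached $\del B_{r_0},\dots,\del B_{r_k}$ in this order. Apply \eqref{eq:time} between consecutive first hitting times and sum:
\[
\mu s\geq\log(r_k/r_0)-CR^{-\sigma}.
\]
Both $r_0/R$ and $r_{k+1}/r_k$ are at most $1+CR^{-\sigma}$, so the first bound follows. It extends to $\rho(x)=0$ by continuity. Letting $s\to\infty$ gives the second.

For the third, choose $r\in(R,2R)$ and $r'\in(4R,8R)$ with $E(r),E(r')<\frac14$. Then $H\leq5R^2$ on $B_R$ by \eqref{eq:max}, whereas $H\geq12R^2$ on $\del B_{r'}$. So a forward trajectory from $B_R$ stays in $B_{8R}$.
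\end{proof}

\subsection{Local energy}
Let $\Pi=\lambda b+\mu x\cdot U$. By \eqref{eq:b} and \eqref{eq:ident},
\begin{equation}\label{eq:Pi}
\grad\Pi=-\Omega U^\perp+(1-\mu)U+\mu x\cdot\grad U .
\end{equation}

\begin{lemma}\label{lem:energy}
For an $\eps$-profile and any $r$ with $E(r)<\frac14$,
\[
\kappa\int_{B_r}|U|^2\leq\int_{\del B_r}\Big(\frac{\mu r}2|U|^2-\Pi\,U\cdot\nn\Big)+C\eps r\big(\eps r+\norm U_{L^2(B_r)}\big),
\]
where $C$ depends only on $\mu$.
\end{lemma}
\begin{proof}
By \eqref{eq:b},
\[
\lambda\dv(bU)=-\kappa|U|^2+\mu\Omega\,x^\perp\cdot U+\lambda\chi b .
\]
Multiplying the first identity in \eqref{eq:ident} by $x$ and integrating, we get
\[
\int_{B_r}\Omega\,x^\perp\cdot U=r\int_{\del B_r}\Big(\frac{|U|^2}2-(U\cdot\nn)^2\Big)+\int_{B_r}\chi\,x\cdot U .
\]
Together these give
\[
\kappa\int_{B_r}|U|^2=\int_{\del B_r}\Big(\frac{\mu r}2|U|^2-\Pi\,U\cdot\nn\Big)+\int_{B_r}\chi\,(\lambda b+\mu x\cdot U).
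\]
By \eqref{eq:max}, $b\leq H\leq\frac54r^2$ in $B_r$. Since $0\leq\chi\leq1$ and $\int\chi\lesssim\eps^2$, the last integral has the required upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Call $R=2^k\geq1$ \emph{good} if the dilate by $R$ of some translate of the profile is $\delta_0$-flat. By \eqref{eq:label} and \eqref{eq:mass}, $\nu(B_L)\leq C'L^{2-\alpha}$ for $L\geq1$, where $C'$ depends on the profile. Also $U(x)=o(|x|)$. Hence all sufficiently large dyadic $R$ are good.

Let $R\geq2$ be good, and let $U$ now denote the corresponding flat profile. It is an $\eps/R$-profile with data $R^{-\alpha}h$. Proposition \ref{prop:travel} gives $\rho\lesssim L$ on $B_L$ for $L\geq1$. So \eqref{eq:mass} yields
\begin{equation}\label{eq:improve}
\nu(B_L)\lesssim\eta L^{2-\alpha}\qquad(L\geq1).
\end{equation}
By Lemma \ref{lem:flat}(a), if $\delta_0$ is small, the continuous map $z\mapsto\mu^{-1}\fint_{B_{1/2}(z)}U$ sends $\overline{B_1}$ into itself. Let $z$ be a fixed point, and set
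\[
\tilde U(x)=2\big(U(z+x/2)-\mu z\big).
\]
Then $\fint_{B_1}\tilde U=0$. For $L\geq1$,
\[
\tilde\nu(B_L)=4\nu(B_{L/2}(z))\leq4\nu(B_{2L})\lesssim\eta L^{2-\alpha}.
\]
If $\eta$ is small compared with $\delta_0$, then $\tilde U$ is $\delta_0$-flat, and $R/2$ is good. By induction, $R=1$ is good.

For the resulting flat translate, Proposition \ref{prop:travel} gives \eqref{eq:traj}, and the argument for \eqref{eq:improve} gives the first bound in \eqref{eq:unif}. Finally, by Lemma \ref{lem:flat}(b) there is $r\in(R,2R)$ with $E(r)<\frac14$ and $\norm U_{L^4(\del B_r)}\leq C_R$. Lemma \ref{lem:energy} then gives the second bound.
\end{proof}

\section{Proof of Main Results}\label{sec:5}
A dilation \eqref{eq:sym} multiplies $u_0$ by $R^{-\alpha}$ and preserves all assertions of the Main Theorem. We may therefore assume that $|\oo|(\T)\leq\eta/2$. In this section, constants may depend on $u_0$.

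Let $h_n$ be mollifications of $\oo$, so that $\norm{h_n}_{L^1}\leq\eta/2$, and put $\omega_{0,n}=r^{-\alpha}h_n(\theta)$. Take $\eps_n\to0$ with $\eps_n^2\leq\eta/2$. Theorems \ref{thm:exist} and \ref{thm:apriori} provide $\delta_0$-flat $\eps_n$-profiles $U_n$ with data $h_n$ that satisfy \eqref{eq:traj} and \eqref{eq:unif}. By Lemma \ref{lem:flat}(c), along a subsequence,
\[
U_n\to U\ \text{ in }L^1_\loc,\qquad U_n\rightharpoonup U\ \text{ in }L^2_\loc,\qquad \Omega_n\rightharpoonup\Omega=\curl U\ \text{ as measures}.
\]
We may assume that $|\Omega_n|$ also converges weakly. The limit $U$ is $\delta_0$-flat and divergence-free, and $|\Omega|(B_R)\lesssim R^{2-\alpha}$ for $R\geq1$. Define $u,\omega$ and $u_n,\omega_n$ by \eqref{eq:ss}. Then
\begin{equation}\label{eq:physmass}
|\omega(t)|(B_L)+|\omega_n(t)|(B_L)\lesssim L^{2-\alpha}\qquad(L\geq1,\ 0<t\leq1).
\end{equation}

\subsection{The limiting equation}
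We have not shown that $U_n\to U$ strongly in $L^2_\loc$. DiPerna and Majda \cite{DM88} discovered that this is unnecessary for steady flows; see also \cite{Sch95}. We prove the same here, using the balance of angular momentum on discs.

\begin{prop}\label{prop:limit}
$U$ solves \eqref{eq:profile}.
\end{prop}
\begin{proof}
Fix $z\in\R^2$. Multiply \eqref{eq:b} by $(x-z)^\perp$ and integrate over $B_r(z)$. The gradient contributes nothing, and \eqref{eq:ident} gives
\[
r\int_{\del B_r(z)}(U_n\cdot\nn)(U_n\cdot\nn^\perp)=\int_{B_r(z)}\big((\chi_n-\kappa)U_n+\mu\Omega_nx^\perp\big)\cdot(x-z)^\perp .
\]
By Lemma \ref{lem:flat}(c), a subsequence converges in $L^2(\del B_r(z))$ for a.e.\ $r$. Moreover $\chi_n\to0$ in $L^2$, and the limit of $|\Omega_n|$ charges at most countably many of these circles. Hence, for a.e.\ $r$,
\begin{equation}\label{eq:torque}
r\int_{\del B_r(z)}(U\cdot\nn)(U\cdot\nn^\perp)=\int_{B_r(z)}\big(-\kappa U+\mu\Omega x^\perp\big)\cdot(x-z)^\perp .
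\end{equation}
Let $\zeta\in C_c^\infty$ be radial about $z$, and write $\Phi=\grad^\perp\zeta=g(|x-z|)(x-z)^\perp$. On $\del B_r(z)$,
\[
(U\otimes U):\grad\Phi=rg'(r)(U\cdot\nn)(U\cdot\nn^\perp).
\]
Integrating \eqref{eq:torque} against $-g'(r)\,dr$, we find that $\langle\mathcal D,\Phi\rangle=0$, where
\[
\mathcal D=\dv(U\otimes U)+\kappa U-\mu\Omega x^\perp .
\]
Since $z$ is arbitrary, the convolution of $\curl\mathcal D$ with every radial mollifier vanishes. So $\mathcal D$ is a gradient. By the second identity in \eqref{eq:ident}, this is \eqref{eq:profile}.
\end{proof}

\subsection{Recovering the initial data}
\begin{lemma}\label{lem:weak}
For $\zeta\in C_c^\infty(\R^2)$ and $0<t\leq1$, we have $|\langle\omega(t)-\omega_0,\zeta\rangle|\leq C_\zeta t^{\mu\gamma}$.
\end{lemma}
\begin{proof}
Let $\zeta$ be supported in $B_L$ with $L\geq1$. Put $\zeta_t=\zeta(t^\mu\cdot)$ and $R=Lt^{-\mu}$. By \eqref{eq:cons},
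\[
\frac d{dt}\langle\omega_n(t),\zeta\rangle=\frac d{dt}\Big(t^\kappa\int\Omega_n\zeta_t\Big)=t^{\kappa-1}\int\Omega_nU_n\cdot\grad\zeta_t .
\]
Since $\chi_n$ is bounded in $L^1\cap L^\infty$, Lemma \ref{lem:flat}(a) gives $U_n=K*(\one_{B_{2R}}\Omega_n)+O(R^{1-\gamma})$ on $B_R$. We symmetrize the contribution of the first term as in \cite{Del91,Sch95}. It equals
\[
\frac12\iint_{B_{2R}\times B_{2R}}K(x-y)\cdot\big(\grad\zeta_t(x)-\grad\zeta_t(y)\big)\,\Omega_n(x)\Omega_n(y)\,dx\,dy,
\]
and the kernel is bounded by $C_\zeta R^{-2}$. Using \eqref{eq:unif} and $\gamma\leq\alpha$, we obtain
\[
\Big|\frac d{dt}\langle\omega_n(t),\zeta\rangle\Big|\leq C_\zeta t^{\kappa-1}\big(R^{2-2\alpha}+R^{2-\alpha-\gamma}\big)\leq C_\zeta t^{\mu\gamma-1}.
\]
For fixed $n$, \eqref{eq:label} and \eqref{eq:reg} show that $\omega_n(t)\to\omega_{0,n}$ pointwise away from the origin as $t\to0$, with $|\omega_n(t,x)|\leq C_n|x|^{-\alpha}$. Integrate from $0$ to $t$ and let $n\to\infty$.
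\end{proof}

\begin{lemma}\label{lem:L1}
After a translation \eqref{eq:sym} of $U$, we have $u(t)\to u_0$ in $L^1_\loc$ as $t\to0+$.
\end{lemma}
\begin{proof}
By \eqref{eq:physmass}, the fields $u(t)-\fint_{B_1}u(t)$ with $t\leq1$ are $C$-flat, and so they are precompact in $L^1_\loc$. Let $v$ be a limit point as $t\to0$. By Lemma \ref{lem:weak}, $v-u_0$ has zero curl and divergence. Since $\int_{B_R}|v-u_0|=o(R^3)$, it is constant. Thus $u(t)\to u_0$ in $L^1_\loc$ modulo constant vectors.

To identify the constants, take a radial $\varphi\in C_c^\infty$ with $\int\varphi=1$, and set
\[
m(R)=\int(U-u_0)(Rx)\varphi(x)\,dx=R^{1-\alpha}\int(u(t)-u_0)\varphi\,dx,\qquad t=R^{-\alpha}.
\]
The function $\dv(x\varphi)$ is radial and has mean zero, so it equals $\Delta\xi$ for some $\xi\in C_c^\infty$. For $R\geq1$, Lemma \ref{lem:weak} gives
\[
Rm'(R)=-R^{1-\alpha}\int(u(t)-u_0)\Delta\xi=R^{1-\alpha}\langle\omega(t)-\omega_0,\grad^\perp\xi\rangle=O(R^{1-\alpha-\gamma}).
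\]
If $\alpha<1$, put $m_\infty=0$. If $\alpha\geq1$, then $m'$ is integrable at infinity, and we put $m_\infty=\lim_{R\to\infty}m(R)$. In both cases $m(R)-m_\infty=o(R^{1-\alpha})$. Therefore $u(t)-t^{\mu-1}m_\infty\to u_0$ in $L^1_\loc$. The translation by $z=m_\infty/\mu$ replaces $u(t,x)$ by $u(t,x+t^\mu z)-t^{\mu-1}m_\infty$, which has the same limit.
\end{proof}

We apply this translation to $U$ and to all $U_n$. They remain $C$-flat, and \eqref{eq:traj}, \eqref{eq:unif} and \eqref{eq:physmass} persist with larger constants.

\begin{prop}\label{prop:strong}
$u(t)\to u_0$ in $L^2_\loc$ as $t\to0+$.
\end{prop}
\begin{proof}
Since $u(t,Lx)=L^{1-\alpha}u(L^{-\alpha}t,x)$, it suffices to work in $B_1$. By Lemma \ref{lem:L1}, we need only show that $\limsup\norm{u(t_k)}_{L^2(B_1)}\leq\norm{u_0}_{L^2(B_1)}$ whenever $t_k\to0$. Choose $n_k$ so large that $\eps_{n_k}\leq t_k^2$ and that $v_k=u_{n_k}(t_k)$ satisfies
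\[
\norm{v_k-u(t_k)}_{L^1(B_k)}\leq\frac1k,\qquad \norm{u(t_k)}_{L^2(B_1)}\leq\norm{v_k}_{L^2(B_1)}+\frac1k .
\]
Then $v_k\to u_0$ in $L^1_\loc$. The field $t_kv_k$ is the dilate of $U_{n_k}$ by $t_k^{-\mu}$, so it is an $\eps$-profile with $\eps\leq t_k^2$. In particular $\dv v_k\to0$ in $L^1\cap L^2$. By \eqref{eq:physmass}, $v_k$ is $C$-flat and $t_kv_k$ is $Ct_k$-flat.

Fix $\tau\in(0,1)$. Apply Proposition \ref{prop:circles} to $t_kv_k$ and Lemma \ref{lem:flat}(c) to $v_k$. For large $k$ we find $r_k\in(1,1+\tau)$ such that, with $D_k=B_{r_k}$,
\[
E(r_k)\leq C_\tau t_k,\qquad \norm{v_k-u_0}_{L^2(\del D_k)}\to0 .
\]
Write $t_k\Pi_k$ for the function $\Pi$ of the profile $t_kv_k$. Then $\Pi_k$ is bounded in $L^2(\del D_k)$. Lemma \ref{lem:energy}, divided by $t_k^2$, gives
\begin{equation}\label{eq:energyk}
\kappa\int_{D_k}|v_k|^2\leq\int_{\del D_k}\Big(\frac{\mu r_k}2|v_k|^2-\Pi_k\,v_k\cdot\nn\Big)+Ct_k\big(1+\norm{v_k}_{L^2(D_k)}\big).
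\end{equation}
In particular $\norm{v_k}_{L^2(D_k)}$ is bounded.

We claim that $\int_{\del D_k}\Pi_kv_k\cdot\nn\to0$. Let $\Phi$ be a smooth divergence-free field. By \eqref{eq:Pi},
\[
\int_{\del D_k}\Pi_k\,\Phi\cdot\nn=-t_k\int_{D_k}(\curl v_k)\,v_k^\perp\cdot\Phi+\int_{D_k}\big((1-\mu)v_k+\mu x\cdot\grad v_k\big)\cdot\Phi .
\]
The first term is $O(t_k)$, by \eqref{eq:ident}, an integration by parts, and the $L^2$ bounds on $D_k$ and $\del D_k$. The second term equals
\[
\mu r_k\int_{\del D_k}v_k\cdot\Phi+\int_{D_k}v_k\cdot\big((1-3\mu)\Phi-\mu x\cdot\grad\Phi\big).
\]
This expression vanishes when $v_k$ is replaced by $u_0$, because $\mu x\cdot\grad u_0=(\mu-1)u_0$. So it tends to zero. By mollifying $\mathring\psi$, we can choose $\Phi$ arbitrarily close to $u_0$ in $L^2(\del B_r)$, uniformly for $r\in[1,2]$. The claim follows.

By homogeneity, $\frac{\mu r}2\int_{\del B_r}|u_0|^2=\kappa\int_{B_r}|u_0|^2$. Hence \eqref{eq:energyk} gives
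\[
\limsup_{k\to\infty}\int_{B_1}|v_k|^2\leq\int_{B_{1+\tau}}|u_0|^2 .
\]
Now let $\tau\to0$.
\end{proof}

\begin{proof}[Proof of the Main Theorem: existence]
By Proposition \ref{prop:limit}, $u$ solves the Euler equations for $t>0$. Dilations act continuously on $L^2_\loc$, so Proposition \ref{prop:strong} gives $u\in C([0,\infty);L^2_\loc)$ with $u(0)=u_0$. Thus $u$ is a weak solution of \eqref{eq:euler}. The convergence $\omega(t)\to\omega_0$ holds in distributions, and hence as measures by \eqref{eq:physmass}.
\end{proof}

\subsection{Integrable data}
Now let $\oo\in L^1$, so that $\omega_{0,n}\to\omega_0$ in $L^1_\loc$. Let $X^n_s$ and $a_n$ be the flow and label of $U_n$. Fix $R\geq1$, and let $L=CR$ with $C$ large. By \eqref{eq:push} and \eqref{eq:traj},
\[
\int_{B_R}(|\Omega_n|-N)_+\leq\int_{B_L}(|\omega_{0,n}|-N)_+\qquad(N>0).
\]
So the $\Omega_n$ are locally equi-integrable, and $\Omega\in L^1_\loc$.

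The curves $Y_n(t,x)=t^\mu X^n_{\log t}(x)$ satisfy
\[
\del_tY_n=u_n(t,Y_n),\qquad Y_n(1,x)=x,\qquad Y_n(0+,x)=a_n(x).
\]
For $t\leq1$, \eqref{eq:traj} shows that $Y_n(t,\cdot)$ maps $B_R$ into $B_L$. By \eqref{eq:liouville}, this injective map preserves area on $G_n=\{|a_n|>\eps_n\}$. The complement of $G_n$ has area $O(\eps_n^2)$. Finally, Lemma \ref{lem:flat}(a) gives
\begin{equation}\label{eq:uL1}
\norm{u_n(t)}_{L^1(B_L)}\lesssim t^{\mu\gamma-1}L^{3-\gamma}\qquad(0<t\leq1).
\end{equation}
So $u_n\to u$ in $L^1((0,1)\times B_L)$, by dominated convergence.

The next proof uses the logarithmic functional of Crippa--De Lellis \cite{CD08}, with the splitting of an integrable vorticity due to Bouchut--Crippa \cite{BC13}.

\begin{prop}\label{prop:labels}
The labels $a_n$ converge locally in measure to a measure-preserving map $a$, and $\Omega=\omega_0\circ a$. Moreover, $\int_{B_R}|a-x|\,dx\lesssim R^{3-\gamma}$ for $R\geq1$.
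\end{prop}
\begin{proof}
Fix $\tau>0$. On $(0,1)\times B_{2L}$, write $\omega$ as the sum of a smooth compactly supported function and a function $f$ with $\norm f_{L^1}\leq\tau$. Extend $f$ by zero. By Lemma \ref{lem:flat}(a), $u=K*f+g$ on $(0,1)\times B_L$, where $g$ is Lipschitz in $x$ uniformly in $t$.

For $d>0$, put $k_d(z)=\one_{\{|z|<3L\}}/(|z|(d+|z|))$, so that $\norm{k_d}_{L^1}=2\pi\log(1+3L/d)$. We have
\[
|K(x-z)-K(y-z)|=\frac{|x-y|}{2\pi|x-z||y-z|}.
\]
If $|x-z|\leq|y-z|$, then $|x-y|\leq2|y-z|$, and so
\[
\frac{|x-y|}{(d+|x-y|)|y-z|}\leq\min\Big\{\frac1{|x-z|},\frac2d\Big\}\leq\frac3{d+|x-z|}.
\]
The other case is symmetric. Consequently, for $x,y\in B_L$ outside a null set,
\[
\frac{|K*f(x)-K*f(y)|}{d+|x-y|}\leq(k_d*|f|)(x)+(k_d*|f|)(y).
\]
Differentiate $\log(1+|Y_n-Y_{n'}|/d)$ in $t$, and integrate over $(0,1)\times(B_R\cap G_n\cap G_{n'})$. Since both flows preserve area there,
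\begin{align*}
\int_{B_R\cap G_n\cap G_{n'}}\log\Big(1+\frac{|a_n-a_{n'}|}d\Big)
&\leq\frac1d\int_0^1\!\!\int_{B_L}\big(|u_n-u|+|u_{n'}-u|\big)\\
&\quad+C_{\tau,R}+4\pi\tau\log\Big(1+\frac{3L}d\Big).
\end{align*}
Use Chebyshev's inequality, let $n,n'\to\infty$, and then let $d\to0$. For each $c>0$ we get
\[
\limsup_{n,n'\to\infty}|B_R\cap\{|a_n-a_{n'}|>c\}|\leq4\pi\tau .
\]
Since $\tau$ and $R$ are arbitrary, $a_n$ converges locally in measure to a map $a$.

By \eqref{eq:push} and Fatou's lemma, the image of Lebesgue measure under $a$ is at most Lebesgue measure. For the reverse inequality, fix $0<l<l'$. Take $R$ so large that $l(1+CR^{-\sigma})<l'$ and $R>l$, and let $e^{\mu s}=R/l$. The set $X^n_s(B_R)$ has area at least $e^{-2\mu s}\pi R^2=\pi l^2$. By \eqref{eq:label} and \eqref{eq:traj}, it lies in $B_{CR}\cap\{|a_n|\leq l(1+CR^{-\sigma})\}$. Letting $n\to\infty$ and then $l\to l'$ gives $|\{|a|<l'\}|\geq|B_{l'}|$. So $a$ preserves measure.

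On $G_n$ we have $\Omega_n=\omega_{0,n}\circ a_n$, and the mass of $|\Omega_n|$ outside $G_n$ tends to zero by \eqref{eq:mass}. Approximating $\omega_0$ in $L^1(B_L)$ by continuous functions and using \eqref{eq:push}, we see that $\Omega_n\to\omega_0\circ a$ in $L^1(B_R)$. Finally,
\[
\int_{B_R\cap G_n}|a_n-x|\leq\int_0^1\norm{u_n(t)}_{L^1(B_L)}\,dt\lesssim R^{3-\gamma}
\]
by \eqref{eq:uL1}, and this bound passes to the limit.
\end{proof}

\begin{proof}[Proof of the Main Theorem: part (a)]
Let $a_t(x)=t^\mu a(t^{-\mu}x)$. These maps preserve measure, and $\omega(t)=\omega_0\circ a_t$ by homogeneity. For $R\geq1$ and $t\leq1$,
\[
|a_t|\leq CR\ \text{ a.e.\ on }B_R,\qquad \int_{B_R}|a_t-x|\lesssim t^{\mu\gamma}R^{3-\gamma}.
\]
If $q\in[1,p]\cap[1,2\mu)$, then $\omega_0\in L^q_\loc$. Approximating $\omega_0$ by continuous functions gives $\omega(t)\to\omega_0$ in $L^q_\loc$. Continuity for $t>0$ follows from \eqref{eq:ss}.

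Let $\zeta$ be bounded and continuous on $\R^2$. The function $w_n(t,x)=\zeta(t^\mu a_n(t^{-\mu}x))$ is constant along the trajectories of $u_n$. By \eqref{eq:liouville},
\[
\del_tw_n+\dv(u_nw_n)=w_n\dv u_n\qquad(t>0).
\]
In the limit, $w=\zeta\circ a_t$ solves $\del_tw+\dv(uw)=0$. Since $a_t$ preserves measure, bounded a.e.\ approximation extends this to all bounded Borel functions $\zeta$. Taking $\zeta=F(\omega_0)$ and using the continuity at $t=0$, we conclude that $\omega$ is a renormalized solution.

If $p\geq\frac43$ and $\mu>\frac23$, then $\omega\in C([0,\infty);L^{4/3}_\loc)$. So $u(t)$ is bounded in $W^{1,4/3}_\loc\subset L^4_\loc$ on bounded time intervals, and $u\omega$ is locally integrable up to $t=0$. Letting $F$ run through truncations of the identity gives the weak form of \eqref{eq:vort}.
\end{proof}

\subsection{Continuity of the profile}
If $\mu>1$ and $\oo\in L^2$, part (a) gives $\Omega\in L^2_\loc$, and so $U\in H^1_\loc$. Part (b) of the Main Theorem therefore follows from the next proposition.

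We use three standard facts in two dimensions; see \cite{CLMS93} and \cite[Chapter 3]{Hel02}. If $V\in H^1_\loc$ and $\Delta Q=\det\grad V$, then $Q\in W^{2,1}_\loc$. The space $W^{1,1}_\loc$ embeds in the Lorentz space $L^{2,1}_\loc$. A function with gradient in $L^{2,1}_\loc$ is continuous.

\begin{prop}
Every solution $U\in H^1_\loc$ of \eqref{eq:profile} is continuous.
\end{prop}
\begin{proof}
By \eqref{eq:profile} and \eqref{eq:ident}, there is a function $H$ that satisfies \eqref{eq:H} and \eqref{eq:mono} a.e. It lies in $W^{1,q}_\loc$ for all $q<2$. The function $Q=\lambda H-\frac12|V|^2$ satisfies
\[
\grad Q=-\kappa V-V\cdot\grad V,\qquad \Delta Q=2\det\grad V-2\mu .
\]
So $\grad Q\in L^{2,1}_\loc$, and $Q$ is continuous.

\emph{Step 1: the oscillation of $H$ on a disc.} Let $D$ be a disc on whose boundary the trace of $H$ is continuous, with minimum $c_*$ and maximum $c^*$. Since $\dv V=-2\mu$, we have $\int V\cdot\grad\zeta=2\mu\int\zeta$ for $\zeta\in W^{1,3/2}_0(D)$. For $\zeta=(H-c^*)_+$, the left side is nonpositive by \eqref{eq:mono}. Hence $H\leq c^*$ in $D$.

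For $c<c'\leq c_*$, put $A(c)=|D\cap\{H<c\}|$ and $S=D\cap\{c<H<c'\}$. The choice $\zeta=\min\{(c'-H)_+,c'-c\}$ gives $\int_S|V|^2\lesssim(c'-c)A(c')$. By Sobolev's inequality and \eqref{eq:H},
\[
(c'-c)^2A(c)\leq\int_D\zeta^2\lesssim\Big(\int_S|\grad H|\Big)^2\lesssim(c'-c)A(c')\int_S(1+\Omega^2).
\]
Suppose $A(c)>0$. Apply this to each interval of a partition $c=c_0<\dots<c_N=c_*$ into equal parts. By the inequality of arithmetic and geometric means,
\[
(c_*-c)\Big(\frac{A(c)}{|D|}\Big)^{1/N}\leq\frac{c_*-c}N\sum_{j<N}\frac{A(c_j)}{A(c_{j+1})}\lesssim\int_D(1+\Omega^2).
\]
Letting $N\to\infty$, we obtain the following bound on the essential oscillation:
\begin{equation}\label{eq:osc}
\osc_DH\leq\osc_{\del D}H+C\int_D(1+\Omega^2).
\end{equation}

\emph{Step 2: $H$ is continuous.} Fix $z$, and let $g(r)=\int_{\del B_r(z)}(1+|\grad V|)$. Then $\int_0^1g^2\,\frac{dr}r<\infty$. The mean of $|V|$ on $\del B_r(z)$ has derivative at most $g/r$ in modulus, so this mean is $O(\sqrt{\log(1/r)})$. Hence, for a.e.\ $r<\frac12$,
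\[
\osc_{\del B_r(z)}H\leq Cg(r)\max_{\del B_r(z)}|V|\leq C_z\,g(r)\big(g(r)+\sqrt{\log(1/r)}\big).
\]
Since $\int_0^{1/2}\frac{dr}{r\log(1/r)}=\infty$, there are such radii $r_j\to0$ with $g(r_j)^2\log(1/r_j)\to0$. By \eqref{eq:osc}, the essential oscillation of $H$ on $B_{r_j}(z)$ tends to zero. As $z$ is arbitrary, $H$ is continuous.

\emph{Step 3: $V$ is continuous.} The function $|V|^2=2(\lambda H-Q)$ is continuous, so $V$ is continuous at its zeros. Near any other point, $V/|V|$ lies in $H^1$, and a direct computation gives
\[
\Big|\grad\frac V{|V|}\Big|=\frac{|V\cdot\grad V-V\dv V|}{|V|^2}=\frac{|V-\grad Q|}{|V|^2}\in L^{2,1}.
\]
So $V/|V|$ is continuous there. Thus $V$ and $U$ are continuous on $\R^2$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Ami88} C. J. Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane. \textit{Acta Math.} \textbf{161} (1988), 71--130.

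\bibitem{BC13} F. Bouchut and G. Crippa, Lagrangian flows for vector fields with gradient given by a singular integral. \textit{J. Hyperbolic Differ. Equ.} \textbf{10} (2013), 235--282.

\bibitem{BS21} A. Bressan and W. Shen, A posteriori error estimates for self-similar solutions to the Euler equations. \textit{Discrete Contin. Dyn. Syst.} \textbf{41} (2021), 113--130.

\bibitem{Cho25} H. Choi, Asymmetric self-similar spiral solutions of 2-D incompressible Euler equations. arXiv:2507.05059

\bibitem{Cho26a} H. Choi, Self-similar solutions of the two-dimensional incompressible Euler equation from large initial data. arXiv:2607.19700

\bibitem{Cho26b} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653

\bibitem{CC26} H. Choi and M. P. Coiculescu, Multi-sink solutions to the self-similar Euler equations. arXiv:2602.15152

\bibitem{Coi26} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Part II: The nonlinear construction. arXiv:2611.10211

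\bibitem{CLMS93} R. Coifman, P.-L. Lions, Y. Meyer, and S. Semmes, Compensated compactness and Hardy spaces. \textit{J. Math. Pures Appl.} \textbf{72} (1993), 247--286.

\bibitem{CIV26} P. Constantin, M. Ignatova, and V. Vicol, On putative self-similarity for incompressible 3D Euler. arXiv:2602.17570

\bibitem{CD08} G. Crippa and C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow. \textit{J. Reine Angew. Math.} \textbf{616} (2008), 15--46.

\bibitem{Del91} J.-M. Delort, Existence de nappes de tourbillon en dimension deux. \textit{J. Amer. Math. Soc.} \textbf{4} (1991), 553--586.

\bibitem{DL89} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces. \textit{Invent. Math.} \textbf{98} (1989), 511--547.

\bibitem{DM87} R. J. DiPerna and A. J. Majda, Concentrations in regularizations for 2-D incompressible flow. \textit{Comm. Pure Appl. Math.} \textbf{40} (1987), 301--345.

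\bibitem{DM88} R. J. DiPerna and A. J. Majda, Reduced Hausdorff dimension and concentration-cancellation for two-dimensional incompressible flow. \textit{J. Amer. Math. Soc.} \textbf{1} (1988), 59--95.

\bibitem{Ell13} V. Elling, Algebraic spiral solutions of 2d incompressible Euler. \textit{J. Differ. Equ.} \textbf{255} (2013), 3749--3787.

\bibitem{Ell16} V. Elling, Self-similar 2d Euler solutions with mixed-sign vorticity. \textit{Comm. Math. Phys.} \textbf{348} (2016), 27--68.

\bibitem{GW78} D. Gilbarg and H. F. Weinberger, Asymptotic properties of steady plane solutions of the Navier--Stokes equations with bounded Dirichlet integral. \textit{Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} \textbf{5} (1978), 381--404.

\bibitem{Hel02} F. H\'elein, \textit{Harmonic maps, conservation laws and moving frames}, 2nd ed. Cambridge University Press, Cambridge, 2002.

\bibitem{HQSZ26a} T. Y. Hou, X. Qin, P. Song, and W. Zhang, Self-similar solutions of the 2D incompressible Euler equations via a Lagrangian construction. arXiv:2610.25783

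\bibitem{HQSZ26b} T. Y. Hou, X. Qin, P. Song, and W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity. arXiv:2610.40553

\bibitem{Kad31} H. Kaden, Aufwicklung einer unstabilen Unstetigkeitsfl\"ache. \textit{Ing.-Arch.} \textbf{2} (1931), 140--168.

\bibitem{Li26} S. Li, Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign. arXiv:2611.39779

\bibitem{NRS96} J. Ne\v{c}as, M. R\r{u}\v{z}i\v{c}ka, and V. \v{S}ver\'ak, On Leray's self-similar solutions of the Navier--Stokes equations. \textit{Acta Math.} \textbf{176} (1996), 283--294.

\bibitem{Pul89} D. I. Pullin, On similarity flows containing two-branched vortex sheets. In: \textit{Mathematical aspects of vortex dynamics}, 97--106. SIAM, Philadelphia, 1989.

\bibitem{Sch95} S. Schochet, The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation. \textit{Comm. Partial Differential Equations} \textbf{20} (1995), 1077--1104.

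\bibitem{SWZ25} F. Shao, D. Wei, and Z. Zhang, Self-similar algebraic spiral solution of 2-D incompressible Euler equations. \textit{Ann. PDE} \textbf{11} (2025), Paper No. 13.

\bibitem{SWZ26} F. Shao, D. Wei, and Z. Zhang, Self-similar algebraic spiral vortex sheets of 2-D incompressible Euler equations. \textit{Ann. PDE} \textbf{12} (2026). arXiv:2505.03309

\bibitem{Yud63} V. I. Yudovich, Non-stationary flow of an ideal incompressible liquid. \textit{USSR Comput. Math. Math. Phys.} \textbf{3} (1963), 1407--1456.

\end{thebibliography}
\end{document}
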